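\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Dcal}{\mathscr{D}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Ucal}{\mathscr{U}}
\newcommand{\Xcal}{\mathscr{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Xan}{X^{\an}}
\newcommand{\Lan}{L^{\an}}
\newcommand{\kcirc}{{K^\circ}}
\newcommand{\metr}{{\|\phantom{a}\|}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
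\theoremstyle{definition}
\newtheorem{art}[theo]{}

\title[Continuity of envelopes from a Frobenius estimate]
{Continuity of Non-Archimedean Plurisubharmonic Envelopes
from a Single Frobenius Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gubler, Jell, K\"unnemann and Martin proved that plurisubharmonic envelopes
in ample classes are continuous on smooth projective varieties over
discretely valued fields of characteristic $p>0$, assuming geometric origin
and resolution of singularities. We give a short proof which needs neither
assumption and works for every complete non-trivially valued
non-archimedean field of characteristic $p$. The theory of test ideals is
replaced by one inequality, valid on an arbitrary model, which comes from
the flatness of Frobenius on the generic fiber. As an application, we remove
the same two assumptions from their solution of the Monge--Amp\`ere equation
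for ample line bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a smooth projective variety $X$ of dimension $n$ with an ample line
bundle $L$. Over the complex numbers, Yau's theorem \cite{Yau} says that
every smooth volume form $\mu$ of mass $\deg_L(X)$ can be written as
\begin{equation}\label{MA equation}
\mu=c_1(L,\metr)^{\wedge n}
\end{equation}
for a semipositive metric $\metr$. Through the work of Zhang \cite{Zha} and
Chambert-Loir \cite{CL}, this \emph{Monge--Amp\`ere equation} also makes
sense on the Berkovich space $\Xan$ over a non-archimedean field $K$. Yuan
and Zhang \cite{YZ} showed that solutions are unique up to scaling. For
discretely valued $K$ of residue characteristic zero and measures carried by
a skeleton, existence is due to Boucksom, Favre and Jonsson \cite{BFJ15},
under an algebraicity hypothesis later removed in \cite{BGJKM}.

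Their method depends on the continuity of the \emph{$\theta$-psh envelope}
\begin{equation}\label{envelope}
P_\theta(u)\coloneqq\sup\{\varphi\mid
\text{$\varphi$ is a $\theta$-psh model function and $\varphi\le u$}\}
\end{equation}
of a continuous function $u$, where $\theta$ is a closed $(1,1)$-form (see
Section \ref{sec:models} for the terminology). They proved continuity in
\cite[Thm.~8.3]{BFJ16} using multiplier ideals on regular models.

Gubler, Jell, K\"unnemann and Martin carried this proof over to discretely
valued fields of characteristic $p$ by means of test ideals. Their main
theorem \cite[Thm.~1.4, Thm.~8.2]{GJKM} gives continuity if $X$ comes from a
$d$-dimensional family over a perfect field $k$ and if resolution of
singularities holds over $k$ in dimension $d+n$. Fang, Gubler and
K\"unnemann \cite{FGK} treated mixed characteristic in a similar way, again
assuming resolution. More recently, Wu \cite{Wu} extended the result in
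residue characteristic zero to normal varieties, and Fang, Han and Xia
\cite{FHX} settled the case of unibranch varieties over algebraically closed
trivially valued fields. For smooth $X$ in characteristic $p$, the latter
authors avoid resolution by taking asymptotic test ideals on
$X\times\mathbb A^1$. This plays the role of a smooth model, which need not
exist when the valuation is non-trivial.

We give an elementary proof of the main theorem of \cite{GJKM}, in the
following unconditional form.

\begin{theo}\label{main}
Let $K$ be a complete non-trivially valued non-archimedean field of
characteristic $p>0$ and let $X$ be a smooth projective variety over $K$.
For every closed $(1,1)$-form $\theta$ with ample de Rham class and every
$u\in C^0(\Xan)$, there is a sequence of $\theta$-psh model functions
converging uniformly to $P_\theta(u)$. In particular, $P_\theta(u)$ is
continuous.
\end{theo}

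When $\theta$ is the curvature of a model metric on $L$, this says that the
semipositive envelope of any continuous metric on $\Lan$ is continuous and
semipositive. (The separate result \cite[Thm.~1.1]{GJKM} on curves also
allows characteristic zero, which we do not consider.)

Here is the idea. Suppose that $u=0$ and that $\theta$ is given by a model
$(\Xcal,\Lcal)$ of $(X,L)$. As in \cite{BFJ16}, the envelope is the
pointwise limit of $b_m/m$, where $b_m$ is the supremum of $\log\|s\|$ over
$s\in H^0(\Xcal,\Lcal^{\otimes m})$. We recall the proof in Section
\ref{sec:models}. Since $X$ is smooth, any section of $\Lcal^{\otimes pm}$
is locally a combination of $p$-th powers of \emph{global} sections of
$\Lcal^{\otimes(m+r)}$, where $r$ and the coefficients are fixed once and
for all. The singularities of $\Xcal$ only cause these coefficients to have
poles along the special fiber. Hence
\[
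b_{pm}\le p\,b_{m+r}+C.
\]
When this is iterated, the errors form a geometric series, and so $b_m/m$
converges uniformly at the rate $O(1/m)$. This is done in Section
\ref{sec:frobenius}. In Section \ref{sec:continuity}, monotonicity of the
envelope gives the result for all $\theta$ and $u$.

The proof uses no test ideals, so it needs neither subadditivity nor uniform
global generation with its underlying vanishing theorem. Since any model
will do, resolution, semi-factorial models, descent to a family over $k$ and
the $dd^c$-lemma drop out as well.

The two steps have familiar relatives. The expansion in $p$-th powers is the
mechanism behind the inclusion
$\mathfrak a\subseteq(\mathfrak a^{[1/p]})^{[p]}$ of Blickle,
Musta\c{t}\u{a} and Smith \cite{BMS}, and paying a fixed factor for
singularities is in the spirit of Takagi's subadditivity formula \cite{Tak}.
The iteration is Tate's telescoping argument for canonical heights.

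In Section \ref{sec:MA}, which is not needed for Theorem \ref{main}, we
deduce the following result. It was obtained in \cite[Thm.~1.5]{GJKM}
assuming geometric origin, resolution and embedded resolution.

\begin{theo}\label{CY}
Let $L$ be an ample line bundle on a smooth projective variety $X$ over a
complete discretely valued field of characteristic $p>0$. Suppose that $\mu$
is a positive Radon measure of mass $\deg_L(X)$ carried by the skeleton of a
projective SNC-model of $X$. Then \eqref{MA equation} holds for some
continuous semipositive metric on $\Lan$.
\end{theo}

\subsection*{Notations and conventions}
The field $K$ is always complete for a non-trivial non-archimedean absolute
value. Its valuation ring is $\kcirc$, its residue field is $\tilde K$, and
$S\coloneqq\Spec\kcirc$. We fix $\varpi\in K$ with $0<|\varpi|<1$. Varieties
are integral. Inequalities between functions on $\Xan$ are meant pointwise.

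\section{Models, envelopes, and integral sections}\label{sec:models}

In this section, $X$ is a projective variety over $K$ and the characteristic
is arbitrary. All of the material is standard.

\begin{art}\label{models}
A \emph{model} of $X$ is a flat proper $S$-scheme $\Xcal$ with generic fiber
$X$. Let $\Lcal$ be a line bundle on $\Xcal$ and put $L\coloneqq\Lcal|_X$.
By a \emph{chart} we mean an affine open subset $\Ucal=\Spec A$ of $\Xcal$
with a frame $t$ of $\Lcal|_\Ucal$. Then $A$ is a subring of
$A_K\coloneqq A[1/\varpi]$. The points of $\Xan$ with reduction in $\Ucal$
form the compact set
\[
V_\Ucal=\{x\in(\Spec A_K)^{\an}\mid |f(x)|\le1\text{ for all }f\in A\}.
\]
If some charts cover $\Xcal$, then the sets $V_\Ucal$ cover $\Xan$. The
metric on $\Lan$ given by $\Lcal$ is defined by $\|t\|=1$ on $V_\Ucal$; we
use the same symbol for its tensor powers. Taking roots, one obtains the
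metrics given by $\Q$-line bundles on models. These are the
\emph{model metrics}.
\end{art}

\begin{art}\label{forms}
The \emph{model functions} are the functions $\varphi=-\log\|1\|$ for model
metrics on $\Ocal_X$. They form a $\Q$-vector space $\Dcal(X)$ containing
the constants $\Q\log|\varpi|$. Let $N^1(\Xcal/S)$ be the finite-dimensional
real vector space of numerical classes of $\R$-line bundles on $\Xcal$,
tested on the curves of the special fiber. A class is \emph{nef} if it is
non-negative on these curves. A \emph{closed $(1,1)$-form} is an element
$\theta$ of
\[
\Zcal^{1,1}(X)\coloneqq\varinjlim\nolimits_{\Xcal} N^1(\Xcal/S).
\]
Its restriction $\{\theta\}\in N^1(X)$ to the generic fiber is its
\emph{de Rham class}. We write $\theta\ge0$ if $\theta$ has a nef
representative. A model metric has a curvature form $c_1(L,\metr)$, the
class of a $\Q$-line bundle giving it, and $dd^c$ is defined on $\Dcal(X)$
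by $c_1(L,\metr e^{-\varphi})=c_1(L,\metr)+dd^c\varphi$. A model function
$\varphi$ is \emph{$\theta$-psh} if $\theta+dd^c\varphi\ge0$.

It is immediate from \eqref{envelope} that $P_\theta(u)$ is increasing in
both $\theta$ and $u$, and that for $\lambda\in\Q_{>0}$ and
$\rho\in\Dcal(X)$ we have
\begin{equation}\label{formal}
P_{\lambda\theta}(\lambda u)=\lambda P_\theta(u),\qquad
P_{\theta+dd^c\rho}(u-\rho)=P_\theta(u)-\rho.
\end{equation}
\end{art}

\begin{art}\label{facts}
A class in $N^1(X)$ or $N^1(\Xcal/S)$ is \emph{ample} if it is a positive
real combination of classes of ample line bundles. We use four basic facts
about models.
\begin{itemize}
\item[(a)] $\Dcal(X)$ is dense in $C^0(\Xan)$ \cite[Thm.~7.12]{Gub}.
\item[(b)] An ample line bundle on $X$ extends to an ample $\Q$-line bundle
on a model, which can be chosen to dominate any given model
\cite[Prop.~4.11]{GM}.
\item[(c)] In $N^1(X)$ and in $N^1(\Xcal/S)$, the ample classes form an open
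cone which is stable under adding nef classes, and a line bundle with ample
class is ample. This is Kleiman's criterion \cite{Kle}, as ampleness on
$\Xcal$ can be checked on the special fiber \cite[Cor.~9.6.4]{EGA}.
\item[(d)] The $\kcirc$-module $H^0(\Xcal,\Lcal)$ is finitely generated (see
\cite{Ull} if the valuation is not discrete). Its formation commutes with
flat base change, so it spans $H^0(X,L)$.
\end{itemize}
\end{art}

\begin{art}\label{setup}
Fix a line bundle $\Lcal$ on a model $\Xcal$ such that $L=\Lcal|_X$ is
ample. Let $\metr$ be its metric and $\theta\coloneqq c_1(L,\metr)$. For
$m\ge1$, we put
\[
H_m\coloneqq H^0(\Xcal,\Lcal^{\otimes m}),\qquad
b_m\coloneqq\sup_{s\in H_m}\log\|s\|\le0.
\]
Thus $b_m=\log|\mathfrak a_m|$ for the base ideal $\mathfrak a_m$ of
$\Lcal^{\otimes m}$. A \emph{Fubini--Study function} is a function
\[
\psi=\frac1m\log\max_{i}\|s_i\|,
\]
where $s_0,\dots,s_N\in H^0(X,L^{\otimes m})$ have no common zero. It is a
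$\theta$-psh model function. Indeed, the $s_i$ define a map
$X\to\mathbb P^N_K$, and the $m$-th power of $\metr e^{-\psi}$ is given by
the nef line bundle $\Ocal(1)$ on the closure of its graph in
$\Xcal\times_S\mathbb P^N_S$.
\end{art}

The next two lemmas follow the first step in the proof of
\cite[Thm.~8.5]{BFJ16}.

\begin{lemma}\label{FS}
Every $\theta$-psh model function $\varphi$ is a uniform limit of
Fubini--Study functions $\psi<\varphi$.
\end{lemma}

\begin{proof}
By \ref{facts}(b), there are a model $\Xcal'$ and $\rho\in\Dcal(X)$ such
that $\metr e^{-\varphi}$ is given by a nef $\Q$-line bundle on $\Xcal'$ and
$\metr e^{-\rho}$ by an ample one. Subtracting a constant from $\rho$, we
arrange $\rho<\varphi$. For rational $0<\varepsilon<1$, put
$\psi\coloneqq(1-\varepsilon)\varphi+\varepsilon\rho<\varphi$. By
\ref{facts}(c), the metric $\metr e^{-\psi}$ is given by an ample $\Q$-line
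bundle. Its $m$-th power is generated by finitely many global sections $s_i$
for a suitable $m$, and then $\max_i\|s_i\|e^{-m\psi}=1$. So $\psi$ is a
Fubini--Study function. Now let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{pointwise}
For large $m$, the function $b_m/m$ is a $\theta$-psh model function.
Pointwise on $\Xan$, we have
\[
\lim_{m\to\infty}b_m/m=\sup_m b_m/m=P_\theta(0).
\]
\end{lemma}

\begin{proof}
By the ultrametric inequality, $b_m=\log\max_i\|s_i\|$ for any finite set of
generators $s_i$ of $H_m$. By \ref{facts}(d), the function $b_m/m$ is
therefore Fubini--Study as soon as $L^{\otimes m}$ is globally generated,
and then $b_m/m\le P_\theta(0)$. Multiplying sections gives
$b_{m+m'}\ge b_m+b_{m'}$, so the limit exists and equals the supremum by
Fekete's lemma.

By Lemma \ref{FS}, it remains to bound a negative Fubini--Study function
$\psi=\frac1m\log\max_i\|s_i\|$ by this supremum. On a chart, write
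$s_i=f_it^m$ with $f_i\in A_K$. Then $\max_{V_\Ucal}|f_i|<1$. The set
$V_\Ucal$ is the Berkovich spectrum of the completion of $A_K$ for the
topology defined by the subgroups $\varpi^jA$. The spectral radius formula
\cite[Thm.~1.3.1]{Ber} thus gives $f_i^k\to0$ in this topology, so
$f_i^k\in A$ for large $k$. Covering $\Xcal$ by finitely many charts, we get
$s_i^k\in H_{mk}$ for all $i$ and large $k$. Hence $\psi\le b_{mk}/(mk)$.
\end{proof}

\section{The Frobenius estimate and uniform convergence}
\label{sec:frobenius}

From now on, $K$ has characteristic $p>0$ and $X$ is smooth. We keep the
notation of \ref{setup}. The model $\Xcal$ may have arbitrary singularities.

\begin{prop}\label{key}
There are $r\in(p-1)\N$ and $C\ge0$ such that
\begin{equation}\label{one step}
b_{pm}\le p\,b_{m+r}+C\qquad\text{for all }m\ge1.
\end{equation}
\end{prop}

\begin{proof}
Let $K'$ be the completion of an algebraic closure of $K$. By flat base
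change and the ultrametric inequality, the functions $b_m$ of the model
$\Xcal\otimes_{\kcirc}K'^\circ$ are the pull-backs of the given ones along
the surjection $(X\otimes_KK')^{\an}\to\Xan$. We may therefore assume that
$K$ is algebraically closed. (The scheme $X$ may become disconnected, which
plays no role in this proof.)

Let $F\colon X\to X$ be the absolute Frobenius. As $X$ is smooth over a
perfect field, $F_*\Ocal_X$ is a vector bundle: a local basis consists of
the monomials with exponents less than $p$ in \'etale coordinates. Since $L$
is ample, there are $r\in(p-1)\N$ and homomorphisms
\[
T_1,\dots,T_N\colon F_*\Ocal_X\longrightarrow L^{\otimes r}
\]
which generate the sheaf $(F_*\Ocal_X)^\vee\otimes L^{\otimes r}$.

Fix a finite covering of $\Xcal$ by charts. On such a chart $(\Spec A,t)$,
write $T_i(f)=\phi_i(f)t^r$. The maps $\phi_i\colon A_K\to A_K$ are additive
and satisfy $\phi_i(g^pf)=g\phi_i(f)$. Let $x_1,\dots,x_l$ generate the
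$\kcirc$-algebra $A$. Every element of $\kcirc$ is a $p$-th power, so $A$ is
spanned over its subring of $p$-th powers by the finitely many monomials
$x^\alpha$ with $0\le\alpha_j<p$. After multiplying all $T_i$ by one large
power of $\varpi$, we have $\phi_i(x^\alpha)\in A$ on every chart of the
covering, and hence
\begin{equation}\label{integral}
\phi_i(A)\subseteq A.
\end{equation}
The $\phi_i$ generate the dual of the finite projective $A_K$-module
$M=F_*A_K$. So the identity in $\operatorname{End}(M)=M^\vee\otimes M$ has
the form $\sum_i\phi_i\otimes g_i$ with $g_i\in A_K$. This means that
\begin{equation}\label{expansion}
f=\sum_{i=1}^N\phi_i(f)^p\,g_i\qquad\text{for all }f\in A_K.
\end{equation}
Choose $C\ge0$ with $|g_i|\le e^C$ on the compact set $V_\Ucal$, for all $i$
and all charts of the covering. None of these choices involves $m$.

Now let $s\in H_{pm}$. The projection formula
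$F_*(L^{\otimes pm})=F_*\Ocal_X\otimes L^{\otimes m}$ allows us to define
global sections
\[
s_i\coloneqq(T_i\otimes\mathrm{id})(s)\in H^0(X,L^{\otimes(m+r)}).
\]
On a chart, $s=ft^{pm}$ with $f\in A$, and $s_i=\phi_i(f)t^{m+r}$. Thus
$s_i\in H_{m+r}$ by \eqref{integral}. By \eqref{expansion}, we have on each
$V_\Ucal$
\[
\log\|s\|\le p\max_i\log\|s_i\|+C\le p\,b_{m+r}+C.
\]
Taking the supremum over $s$ proves \eqref{one step}.
\end{proof}

\begin{theo}\label{uniform}
With $C$ as in Proposition \ref{key}, we have for all large $m$
\[
0\le P_\theta(0)-\frac{b_m}{m}\le\frac Cm\qquad\text{on }\Xan.
\]
\end{theo}

\begin{proof}
The first inequality is part of Lemma \ref{pointwise}. Write $r=(p-1)a$ and
put $\beta_k\coloneqq b_{k+pa}+C$ for $k\ge1$. Then \eqref{one step} for
$m=k+a$ gives
\[
\beta_{pk}=b_{p(k+a)}+C\le p\,b_{k+pa}+2C\le p\,\beta_k.
\]
Hence $p^{-j}\beta_{p^jk}\le\beta_k$ for all $j$. By Lemma \ref{pointwise},
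the left hand side tends pointwise to $kP_\theta(0)$ as $j\to\infty$. Since
$P_\theta(0)\le0$, we obtain for $m=k+pa$
\[
mP_\theta(0)\le kP_\theta(0)\le\beta_k=b_m+C.\qedhere
\]
\end{proof}

\section{Continuity of the envelope in an ample class}\label{sec:continuity}

It remains to pass to real forms and continuous functions. We use the
following well-known version of \ref{facts}(b) for real classes (compare
\cite[Prop.~5.2]{BFJ16}).

\begin{lemma}\label{ample form}
If $\theta\in\Zcal^{1,1}(X)$ has ample de Rham class, then there is
$\rho\in\Dcal(X)$ such that $\theta+dd^c\rho$ is represented by an ample
class on a model.
\end{lemma}

\begin{proof}
Represent $\theta$ on a model $\Xcal_0$. The classes in $N^1(\Xcal_0/S)$
with ample restriction to $X$ form an open cone. So
$\theta=\sum_{i=1}^ka_i\theta_i$, where $a_i>0$ and $\theta_i$ is the class
of a line bundle on $\Xcal_0$ which is ample on $X$. Applying \ref{facts}(b)
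repeatedly, we find models $\Xcal_k\to\dots\to\Xcal_0$ and
$\rho_i\in\Dcal(X)$ such that $\theta_i+dd^c\rho_i$ is ample on $\Xcal_i$.
On $\Xcal_k$, all these classes are nef and the last one is ample. By
\ref{facts}(c), the class $\theta+\sum_ia_i\,dd^c\rho_i$ is ample on
$\Xcal_k$, and so is $\theta+\sum_iq_i\,dd^c\rho_i$ for rational $q_i$ close
to $a_i$. Take $\rho\coloneqq\sum_iq_i\rho_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho$ as in Lemma \ref{ample form} and subtract a constant from it so
that $u-\rho\ge1$. By \eqref{formal}, we may replace $(\theta,u)$ by
$(\theta+dd^c\rho,u-\rho)$. Then $u\ge1$ and $\theta=\sum_ia_i\omega_i$,
where $a_i>0$ and the $\omega_i$ are classes of ample line bundles on a
model.

Fix a rational number $\lambda>1$. Choose rational numbers
$a_i'\in[a_i,\lambda a_i]$ and put $\theta'\coloneqq\sum_ia_i'\omega_i$.
Using \ref{facts}(a), choose a model function $u'$ between $u$ and
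$\lambda u$. Thus
\[
\theta\le\theta'\le\lambda\theta,\qquad u\le u'\le\lambda u.
\]
For a suitable integer $N\ge1$, the form $\eta\coloneqq N(\theta'+dd^cu')$
is the class of a line bundle on a model which is ample on $X$. We have
$P_{\theta'}(u')=u'+P_\eta(0)/N$ by \eqref{formal}. Theorem \ref{uniform}
and Lemma \ref{pointwise}, applied to $\eta$, therefore give a $\theta'$-psh
model function $\varphi\le u'$ with $P_{\theta'}(u')\le\varphi+(\lambda-1)$.

The model function $\psi\coloneqq\varphi/\lambda$ is $\theta$-psh and
satisfies $\psi\le u$. Hence
\[
\psi\le P_\theta(u)\le P_{\theta'}(u')\le\lambda\psi+(\lambda-1)
\le\psi+(\lambda-1)(1+\sup u).
\]
Letting $\lambda\to1$ proves the theorem.
\end{proof}

\section{Application to the Monge--Amp\`ere equation}\label{sec:MA}

We now prove Theorem \ref{CY}. We follow the variational method of
\cite{BFJ15}, with the volume functional of Kontsevich and Tschinkel studied
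in \cite{BGJKM}. To avoid resolution, we work with the given SNC-model only
and maximize over continuous functions. No capacity estimates are needed;
for another way around them, see \cite[\S8.2]{MW}.

Let $K$ be discretely valued with uniformizer $\varpi$, normalized so that
$v\coloneqq-\log|\cdot|$ has $v(\varpi)=1$. Let $\Xcal$ be a projective
\emph{SNC-model}, that is, a regular model whose special fiber is supported
on a simple normal crossing divisor. By regularity, $L$ extends to a line
bundle $\Lcal$ on $\Xcal$, and we use the notation of \ref{setup}. Let
$\Pcal$ be the closure in $C^0(\Xan)$ of the set of $\theta$-psh model
functions. The continuous semipositive metrics on $\Lan$ are the metrics
$\metr e^{-\varphi}$ with $\varphi\in\Pcal$. We write
$\MA(\varphi)\coloneqq c_1(L,\metr e^{-\varphi})^{\wedge n}$.

\begin{art}\label{skeleton}
We recall the skeleton $\Delta\subset\Xan$ of $\Xcal$ from
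\cite[\S2.4, \S3.1]{MN}. Let $\xi$ be a generic point of an intersection of
$l+1$ components of the special fiber, with multiplicities $N_0,\dots,N_l$
and local equations $z_0,\dots,z_l$. It determines a face
\[
\sigma=\bigl\{w\in\R_{\ge0}^{l+1}\bigm|\textstyle\sum_iN_iw_i=1\bigr\}
\]
of $\Delta$, and $\Delta$ is the union of these finitely many faces. The
point $w$ is a valuation $v_w$ of $K(X)$ with $v_w(z_i)=w_i$. Its center
specializes to $\xi$, and equals $\xi$ if all $w_i>0$. There is a continuous
retraction $\tau\colon\Xan\to\Delta$, so $\Delta$ is connected. For
$x\in\Xan$, the reduction $\red(\tau(x))$ specializes to $\red(x)$, and
$|f(x)|\le|f(\tau(x))|$ for all $f\in\Ocal_{\Xcal,\red(x)}$.
\end{art}

In residue characteristic zero, the next lemma is due to Boucksom, Favre and
Jonsson (see \cite[Thm.~6.1]{BFJ16} for the equicontinuity). We prove it by
counting dimensions.

\begin{lemma}\label{equicontinuity}
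Every $\varphi\in\Pcal$ satisfies $\varphi\le\varphi\circ\tau$. On each face
of $\Delta$, the functions in $\Pcal$ are Lipschitz with a common constant.
\end{lemma}

\begin{proof}
Both properties pass to maxima and uniform limits. By Lemma \ref{FS}, it
suffices to prove them for the functions $\frac1m\log\|s\|$ with
$0\ne s\in H_m$. The inequality is then clear from \ref{skeleton}.

Fix $\xi$ and $\sigma$ as above and a frame $t$ of $\Lcal$ at $\xi$. Put
$f\coloneqq s/t^m$, so that $\log\|s\|$ is the function $w\mapsto-v_w(f)$ on
$\sigma$. We use $w_1,\dots,w_l$ as coordinates on $\sigma$. Call an
interior point $w$ \emph{generic} if $1,w_1,\dots,w_l$ are linearly
independent over $\Q$. Lift a transcendence basis of the residue field of
$\xi$ over $\tilde K$ to $z_{l+1},\dots,z_n\in\Ocal_{\Xcal,\xi}$. For
generic $w$ and any polynomial over $K$ in $z=(z_1,\dots,z_n)$, we have
\begin{equation}\label{gauss}
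v_w\Bigl(\sum_\alpha c_\alpha z^\alpha\Bigr)
=\min_\alpha\bigl(v(c_\alpha)+\alpha_1w_1+\dots+\alpha_lw_l\bigr).
\end{equation}
To see this, group the terms according to $(\alpha_1,\dots,\alpha_l)$. The
formula holds for each group because the residues of $z_{l+1},\dots,z_n$ are
algebraically independent, and distinct groups have distinct valuations.

As $L$ is ample, there are $\nu\ge1$ and $0\ne h\in H^0(X,L^{\otimes\nu})$
such that the rational sections $hz_1,\dots,hz_n$ and $h/t$ are regular on
$X$. Choose an integer $M$ with $h^0(X,L^{\otimes\nu(n+1)k})<Mk^n$ for all
$k\ge1$. These choices do not depend on $s$ or $m$. Since $h^mf=s(h/t)^m$ is
regular, the $M(Mm)^n$ products
\[
h^{(n+1)Mm}z^\alpha f^j\qquad
(0\le\alpha_1,\dots,\alpha_n<Mm,\ \ 0\le j<M)
\]
are global sections of $L^{\otimes\nu(n+1)Mm}$. They are linearly dependent
by the choice of $M$. So $\sum_jQ_j(z)f^j=0$ for polynomials $Q_j$, not all
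zero, of degree less than $Mm$ in each variable.

At a generic $w$, two non-zero terms of this sum have the same valuation. By
\eqref{gauss}, the number $v_w(f)$ is thus the value at $w$ of one of
finitely many affine functions whose partial derivatives have absolute value
at most $Mm$. Generic points are dense and $w\mapsto v_w(f)$ is continuous,
so the same holds for every $w\in\sigma$. Restricting to segments, we see
that $v_w(f)/m$ is $M$-Lipschitz for the $\ell^1$-norm.
\end{proof}

\begin{art}\label{volumes}
For $u\in C^0(\Xan)$, consider the $\kcirc$-lattices
\[
\Lambda_m(u)\coloneqq\{s\in H^0(X,L^{\otimes m})\mid\log\|s\|\le mu\}.
\]
The \emph{non-archimedean volume} is
\[
\vol(u,u')\coloneqq\limsup_{m\to\infty}\frac{n!}{m^{n+1}}\,
\ell\bigl(\Lambda_m(u)/\Lambda_m(u')\bigr),
\]
where $\ell$ denotes the signed relative length of two lattices. We use the
following two results, valid in any characteristic, from
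\cite[Thm.~A with the comment following it, and Thm.~B]{BGJKM}. If
$u,u'\in\Pcal$, then the $\limsup$ is a limit. If $\varphi\in\Pcal$ and
$g\in C^0(\Xan)$, then
\begin{equation}\label{differentiability}
\vol(\varphi+\varepsilon g,\varphi)
=\varepsilon\int g\,\MA(\varphi)+o(\varepsilon)
\qquad(\varepsilon\in\R,\ \varepsilon\to0).
\end{equation}
\end{art}

\begin{proof}[Proof of Theorem \ref{CY}]
Let $\Xcal$ be the model whose skeleton carries $\mu$. Fix
$\varphi_0\in\Pcal$ and define a functional on $C^0(\Xan)$ by
\[
G(u)\coloneqq\vol(u,\varphi_0)-\int u\,d\mu.
\]
The first term is increasing in $u$. Adding a constant $c$ to $u$ changes it
by $c\deg_L(X)$, since $\Lambda_m(u+c)$ lies between
$\varpi^{-\lfloor mc\rfloor}\Lambda_m(u)$ and
$\varpi^{-\lceil mc\rceil}\Lambda_m(u)$. Hence $G$ is finite, invariant
under adding constants, and continuous for the supremum norm.

By Theorem \ref{main}, we have $P_\theta(u)\in\Pcal$. Moreover,
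$\Lambda_m(P_\theta(u))=\Lambda_m(u)$. Indeed, if $s\in\Lambda_m(u)$ and
$\psi\le u$ is any Fubini--Study function, then
$\max(\psi,\frac1m\log\|s\|)$ is a Fubini--Study function below $u$, hence
below $P_\theta(u)$. Since $P_\theta(u)\le u$, we conclude that
\begin{equation}\label{improve}
G(u)\le G(P_\theta(u)).
\end{equation}

Thus $G$ has a maximizing sequence $\varphi_j\in\Pcal$, which we normalize
by $\max_\Delta\varphi_j=0$. As $\Delta$ is connected, Lemma
\ref{equicontinuity} and the Arzel\`a--Ascoli theorem allow us to assume
that $\varphi_j|_\Delta$ converges uniformly to some $f\in C^0(\Delta)$. We
have $\varphi_j\le\varphi_j\circ\tau$ with equality on the support of $\mu$,
so
\[
G(\varphi_j)\le G(\varphi_j\circ\tau)\longrightarrow G(f\circ\tau).
\]
Therefore $f\circ\tau$ maximizes $G$. By \eqref{improve}, so does
$\varphi\coloneqq P_\theta(f\circ\tau)\in\Pcal$.

Relative lengths are additive and $\vol(\varphi,\varphi_0)$ is a limit. So
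\eqref{differentiability} yields
\[
0\ge G(\varphi+\varepsilon g)-G(\varphi)
=\varepsilon\Bigl(\int g\,\MA(\varphi)-\int g\,d\mu\Bigr)+o(\varepsilon)
\]
for every $g\in C^0(\Xan)$. Since $\varepsilon$ may have either sign, we get
$\MA(\varphi)=\mu$.
\end{proof}

\end{document}
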